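# The minimax rate for estimating the perimeter of a smooth set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $n$ independent points, uniformly distributed on a compact set $S\subset\mathbb R^d$ whose boundary has Hölder smoothness $\beta>1$, and wish to estimate the perimeter (surface area) of $S$. For $\beta$ below an explicit threshold, which always exceeds $2$, we prove that the minimax risk has the exact order

$$
n^{-\frac{2(\beta-1)(4\beta+2d-3)}{(\beta+d-1)(4\beta+d-2)}}.
$$

From the threshold on, the risk is that of estimating the volume, up to a factor $\sqrt{\log n}$. For planar sets of bounded curvature the optimal rate is therefore $n^{-3/4}$, whether or not the set is convex. The estimator is a U-statistic of order two, whose bias is controlled by the smoothing effect of convolution.

## 1. Introduction

The recovery of a perimeter from random points has been studied since Rényi and Sulanke (1964). They found that, for a smooth planar convex body, the perimeter of the convex hull of a uniform sample falls short by a quantity of order $n^{-2/3}$; see also Bräker and Hsing (1998). Arias-Castro and Rodríguez-Casal (2017) dispensed with convexity. If a ball of fixed radius rolls freely inside and outside $S\subset\mathbb R^2$, their $\alpha$-shape estimator converges at the rate $n^{-2/3}$, up to logarithms. Higher dimensions were treated by Aaron, Cholaquidis and Fraiman (2022). For the model in which points outside $S$ are also observed, see Cuevas, Fraiman and Rodríguez-Casal (2007), Pateiro-López and Rodríguez-Casal (2008), Jiménez and Yukich (2011) and García Trillos, Slepčev and von Brecht (2017). Kim and Korostelev (2000) studied minimax estimation of functionals of a planar boundary fragment, including its length.

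For the area of such planar sets, the bias of order $n^{-2/3}$ can be removed, and the optimal rate is $n^{-5/6}$ (Gayraud (1997), Baldin and Reiß (2016), Arias-Castro, Pateiro-López and Rodríguez-Casal (2019)). As far as we know, it has remained open whether $n^{-2/3}$ can be improved for the perimeter under bounded curvature alone, and whether $n^{-5/6}$ can be reached. We show that the optimal rate is $n^{-3/4}$. More generally, we find the minimax exponent in every dimension and for every smoothness $\beta>1$. Under bounded curvature ($\beta=2$) the exact rate is

$$
n^{-2(2d+5)/((d+1)(d+6))}.
$$

Our starting point is an observation of Giné and Nickl (2008) on the estimation of $\int f^2$. The bias of the usual kernel U-statistic is governed by the convolution of $f$ with its reflection, and this function is twice as smooth as $f$. We extend the observation to nonlinear functions of difference quotients. If the boundary is locally the graph of $g$, then replacing its slopes by difference quotients over a distance $\ell$, suitably averaged, changes the perimeter by only $O(\ell^{2(\beta-1)})$, although the slopes have smoothness $\beta-1$. A difference quotient involves just two boundary points, so the resulting functional can be estimated from pairs of observations.

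A pilot estimator then tells us which pairs to use: those close to the boundary and nearly parallel to it. This reduces the variance enough for $\ell$ to be taken far below the resolution of the pilot. The lower bound shows that the remaining uncertainty about the height and slope of the boundary really does hide finer oscillations. Remarks 1 and 2 compare our approach with earlier work.

## 2. Basic setup

Throughout, $d\ge2$, $m=d-1$, $\beta>1$ and $s=\beta-1$. For $t>0$, let $\|f\|_t$ be the sum of the sup-norms of the derivatives of $f$ of order less than $t$ and of the $(t-\lceil t\rceil+1)$-Hölder constants of those of order $\lceil t\rceil-1$. The corresponding space is $C^t$. We denote by $\mathcal S=\mathcal S(\beta,R)$ the class of nonempty sets

$$
S=\{F\ge0\}\subset[-R,R]^d,\qquad \|F\|_\beta\le R,\qquad |F|+|\nabla F|\ge 1/R\ \text{ on }\mathbb R^d.
$$

Sets in a fixed cube that satisfy the rolling condition with a fixed radius belong to $\mathcal S(2,R)$ for some $R$; take a truncated signed distance for $F$ (cf. Walther (1999)). We write $\operatorname{Per}(S)$ for the surface measure of $\partial S$ and $V=|S|$ for the volume. Both are bounded on $\mathcal S$, and $V$ is bounded away from zero.

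The observations $X_1,\dots,X_n$ are independent and uniform on $S$. Constants $c,C>0$ depend only on $d,\beta,R$, and $n$ is assumed large. The two exponents in our results are

$$
\gamma_1=\frac{2\beta+m}{2(\beta+m)},\qquad
\gamma_2=\frac{2(\beta-1)(4\beta+2m-1)}{(\beta+m)(4\beta+m-1)}.
$$

One has $\gamma_2<\gamma_1$ exactly when $\beta<\beta_d$, where $\beta_d$ is the larger root of $8\beta^2+(2m-18)\beta-m^2-7m+4$. In particular $\beta_d>2$ for all $d$, and $\beta_2=1+\sqrt{3/2}$. We use the scales

$$
h=n^{-1/(\beta+m)},\quad \delta=h^\beta,\quad \kappa=h^{s},\quad \tau=h^{m/(4\beta+m-1)},\quad \ell=\tau h.
$$

Here $h$ is the resolution of the pilot, and $\delta$ and $\kappa$ are its errors in height and slope. Direct computation gives

$$
n\delta h^m=1,\qquad \sqrt{\delta/n}=\delta h^{m/2}=n^{-\gamma_1},\qquad \ell^{2s}=n^{-\gamma_2}, \tag{1}
$$

$$
\frac{\delta\kappa}{n^2\ell^{m+3}}=\ell^{4s},\qquad
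\frac{\kappa^3}{n\ell}=\tau^{m+2}\ell^{4s},\qquad
\kappa^2h^{m/2}=\tau^{(m+3)/2}\ell^{2s}. \tag{2}
$$

We also fix a smooth $\zeta:\mathbb R^m\to[0,1]$, supported in $(-1,1)^m$, with $\sum_{j\in\mathbb Z^m}\zeta(\cdot-j)=1$.

*Local coordinates.* An *atlas* consists of a set $S^\circ$ and finitely many charts. After a rigid motion, a chart is a pair of boxes $B=D\times(-b,b)$ and $B'=D'\times(-b,b)$, where $D'\Subset D$ are open cubes in $\mathbb R^m$, together with a function $\chi\in C_c^\infty(B')$. The atlas *serves* $S$ if $S\setminus\bigcup B'=S^\circ$, if $\sum\chi=1$ on $\partial S$, and if in each chart

$$
S\cap B=\{(x,y)\in B:y\le g(x)\},\qquad |g|\le b/2,\qquad \|g\|_{C^\beta(D)}\le C.
$$

Every $S_0\in\mathcal S$ has an atlas that serves all members of $\mathcal S$ near $S_0$ in Hausdorff distance. Indeed, any sequence of defining functions has a subsequence converging in $C^1_{\rm loc}$ to a defining function. The sets then converge in Hausdorff distance and their boundaries converge in $C^1$, so the implicit function theorem applies uniformly. The same argument shows that $\mathcal S$ is compact.

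Hence there are $r_0>0$ and a finite $r_0/4$-net of $\mathcal S$, each element of which has an atlas serving all members of $\mathcal S$ within distance $r_0$ of it. Choose the element closest to $\{X_1,\dots,X_n\}$. The sample is within $r_0/4$ of $S$ except with probability $Ce^{-cn}$, and in that case the chosen atlas serves $S$. There are finitely many atlases, and our estimators will be bounded. It therefore suffices to prove upper bounds for one fixed atlas that serves $S$.

Let $d\theta$ be the uniform probability on the unit sphere of $\mathbb R^m$. Put $\Psi(t)=\sqrt{\pi/2}\,E\big|N_0+t|N_1|\big|$, where $N_0\in\mathbb R$ and $N_1\in\mathbb R^m$ are independent and standard normal. Then $\Psi$ is smooth, and

$$
\int\Psi(\theta\cdot p)\,d\theta=\sqrt{\pi/2}\,E|N_0+N_1\cdot p|=\sqrt{1+|p|^2}.
$$

This is a form of Cauchy's surface area formula. It shows that $\operatorname{Per}(S)$ is the sum over the charts of

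$$
T=\iint\Lambda(x,g(x),\partial_\theta g(x))\,dx\,d\theta,\qquad \Lambda(x,y,p)=\chi(x,y)\Psi(p). \tag{3}
$$

Since $\nabla g$ is bounded, we may cut off $\Psi$ and assume that $\Lambda\in C_c^\infty$.

*Convolutions.* Let $\varphi$ be a Schwartz function whose Fourier transform has compact support and equals one near the origin. Write $\varphi_t=t^{-m}\varphi(\cdot/t)$ for $0<t\le1$. If $f\in C^{s'}$, $s'>0$, is supported in $[-1,1]^m$ and $w\in C^s$, then

$$
\Big|\int f\,(w-\varphi_t*w)\Big|\le Ct^{s+s'}\|f\|_{s'}\|w\|_s, \tag{4}
$$

$$
\Big|\int f\,\partial_\theta^q(\varphi_t*w)\Big|\le Ct^{s+s'-q}\|f\|_{s'}\|w\|_s\qquad(q>s+s'). \tag{5}
$$

This is the smoothing property used by Giné and Nickl (2008), in Hölder form. To verify it, put $\bar f(x)=f(-x)$. The $i$th Littlewood–Paley blocks of $f$ and $w$ have norms $O(2^{-is'})$ in $L^1$ and $O(2^{-is})$ in $L^\infty$, respectively. By Young's inequality, the $i$th block of $\bar f*w$ has sup-norm $O(2^{-i(s+s')})$. Now (4) and (5) are the standard approximation and Bernstein inequalities in $B^{s+s'}_{\infty,\infty}$ (Triebel (1983)), applied to $\bar f*w$ at the origin.

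*U-statistics.* The first half of the sample is reserved for the pilot, and $E'$ and $\operatorname{Var}'$ are conditional on it. We write $U^{(1)}(\phi)$ for the average of $\phi(X_i)$ over the second half, and $U^{(2)}(\phi)$ for the average of $\phi(X_i,X_j)$ over its ordered pairs $i\ne j$. Thus $E'U^{(1)}(\phi)=V^{-1}\int_S\phi$ and $E'U^{(2)}(\phi)=V^{-2}\iint_{S^2}\phi$. Hoeffding's decomposition gives

$$
\operatorname{Var}'U^{(2)}(\phi)\le \frac C{n^2}\iint_{S^2}\phi^2
+\frac Cn\int_S\Big[\Big(\int_S\phi(X,X')\,dX'\Big)^2+\Big(\int_S\phi(X',X)\,dX'\Big)^2\Big]dX. \tag{6}
$$

## 3. Estimation of $\operatorname{Per}(S)$

We first describe the estimator in one chart. For each cube $Q_j=h(j+[-1,1]^m)\subset D$, $j\in\mathbb Z^m$, consider the polynomials $P$ of degree less than $\beta$ whose graphs lie on or above all first-half observations in $Q_j\times(-b,b)$. Let $P_j$ minimize $\int_{Q_j}P$ among them. We take the minimizer of least $L^2(Q_j)$-norm, and zero if there is none. The pilot is the smooth function

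$$
\hat g(x)=\sum_j\zeta(x/h-j)P_j(x).
$$

Let $L=2^J$ be the least power of two exceeding $C_0\log n$, where $C_0$ is a large constant.

We expand (3) about $\hat g$. With $\Lambda$ and its partial derivatives evaluated at $(x,\hat g(x),\partial_\theta\hat g(x))$, the terms of order zero and one are described by

$$
T_0=\iint\Lambda\,dx\,d\theta,\qquad
\omega(x)=\int\big[\Lambda_y-\partial_\theta(\Lambda_p)\big]\,d\theta,
$$

where $\partial_\theta$ is the total derivative in $x$. Put $\phi(x,y)=\omega(x)1\{y>\hat g(x)-L\delta\}$ on $B$, and $\phi=0$ elsewhere.

The remainder will be split according to the size of the pilot error. Let $\rho$ be smooth on $\mathbb R^2$, equal to one on $[-1,1]^2$ and supported in $[-2,2]^2$. Set $\rho_0=\rho$ and $\rho_i=\rho(2^{-i}\cdot)-\rho(2^{1-i}\cdot)$ for $1\le i\le J$. For $a=(a_1,a_2)$ define

$$
\Theta_i(x,y,p,a)=\frac{\rho_i(a)}{\kappa^2}\Big[\Lambda(x,y+\delta a_1,p+\kappa a_2)-(\Lambda+\delta a_1\Lambda_y+\kappa a_2\Lambda_p)(x,y,p)\Big],
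$$

and abbreviate $\Theta_i^{x,\theta}(a)=\Theta_i(x,\hat g(x),\partial_\theta\hat g(x),a)$. We have $\delta\le\kappa\le1/L$. By Taylor's formula with integral remainder, any derivative of $\Theta_i$ that involves $q$ differentiations in $a$ is therefore

$$
O(2^{(2-q)i}). \tag{7}
$$

Fix an integer $N>2s$ and a smooth function $k$, supported in $[1/2,1]$, with $\int k=1$ and $\int r^qk(r)\,dr=0$ for $1\le q<N$. Let $K$ be the bounded radial function on $\mathbb R^m$ for which $\int Kf=\iint k(r)f(r\theta)\,dr\,d\theta$ for all $f$. Put $\ell_i=2^i\ell$, so that $\ell_i\le h$. For $X=(x,y)$ and $X'=(x',y')$ in $B$, and $z=x'-x$, set

$$
\Phi_i(X,X')=\frac{\kappa^2}{\ell_i^m}K\Big(\frac z{\ell_i}\Big)\,
\Theta_i^{x,z/|z|}\Big(\frac{y-\hat g(x)}{\delta},\ \frac{y'-\hat g(x')-y+\hat g(x)}{\kappa|z|}\Big).
$$

Let $\phi_i=\partial_y\partial_{y'}\Phi_i$ on $B\times B$, and $\phi_i=0$ elsewhere.

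To estimate the volume, let $\hat S$ be the union of $S^\circ$ and the sets $\{(x,y)\in B':y\le\hat g(x)-L\delta\}$ from all charts, and put $\hat V=|\hat S|/\max\{U^{(1)}(1_{\hat S}),1/2\}$. Our estimator of $T$ is

$$
\hat T=T_0-L\delta\int\omega+\hat V\,U^{(1)}(\phi)+\hat V^2\sum_{i=0}^JU^{(2)}(\phi_i). \tag{8}
$$

Finally, $\widehat{\operatorname{Per}}_n$ is the sum of the $\hat T$ over the charts, truncated to $[0,\sup_{\mathcal S}\operatorname{Per}]$.

**Theorem 1.** *For all $d\ge2$, $\beta>1$ and $R$,*

$$
\sup_{S\in\mathcal S(\beta,R)}\Big(E\big(\widehat{\operatorname{Per}}_n-\operatorname{Per}(S)\big)^2\Big)^{1/2}
\le C\big(n^{-\gamma_2}+n^{-\gamma_1}\sqrt{\log n}\big).
$$

*In particular, the left-hand side is $O(n^{-\gamma_2})$ if $\beta<\beta_d$.*

**Proof.** Put $e=g-\hat g$. For the $O(h^{-m})$ indices $j$ such that $Q_j$ meets $D'$, put $e_j(u)=\delta^{-1}e(h(j+u))$. We need the following properties of the pilot, whose proof is postponed.

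**Lemma 1.** *There are random variables $Z_j\ge1$ and an event $\Omega$, determined by the first half of the sample, such that $\Pr(\Omega^c)\le n^{-2}$ and $E(Z_j^q1_\Omega)\le C_q$ for every $q$. On $\Omega$, in every chart,*

$$
\|e_j\|_{C^\beta([-3,3]^m)}\le Z_j\le L,\qquad \sup_{D'}|D^2\hat g|\le C(1+Lh^{\beta-2}).
$$

The event $\Omega^c$ contributes $O(n^{-2})$ to the mean squared error, which is negligible because $\gamma_1<1$. We work on $\Omega$, where $|e|\le L\delta$ and $|\nabla e|\le L\kappa$ within distance $h$ of $D'$. Since $\sum_i\rho_i=1$ on $[-L,L]^2$, an integration by parts yields the exact expansion

$$
T=T_0+\int\omega e+\sum_{i=0}^JT_{2,i},\qquad
T_{2,i}=\kappa^2\iint\Theta_i^{x,\theta}\Big(\frac{e(x)}\delta,\frac{\partial_\theta e(x)}\kappa\Big)dx\,d\theta. \tag{9}
$$

Moreover, $\int\omega e=\int_S\phi-L\delta\int\omega$. The function $\Phi_i$ vanishes unless $y$ and $y'$ are within $5L\delta$ of $g(x)$ and $g(x')$. Integrating $\phi_i$ vertically therefore gives

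$$
H_i:=\iint_{S^2}\phi_i=\iint\Phi_i\big((x,g(x)),(x',g(x'))\big)\,dx\,dx'. \tag{10}
$$

*Bias:* We must compare $H_i$ with $T_{2,i}$. They differ in that $\partial_\theta e$ has been replaced by a difference quotient. The next lemma shows that, after averaging against $k$, the error has order $2s$ rather than $s$.

**Lemma 2.** *Let $M\ge1$, and let $v$ (vector valued) and $w$ be functions on $\mathbb R^m$ with $\|v\|_s,\|w\|_s\le M$. Suppose that the derivatives of $\Theta$ of order at most $2N$ are bounded by $M$. For a unit vector $\theta$, put*

$$
A_rw=\int_0^1w(\cdot+tr\theta)\,dt,\qquad I(r)=\int\zeta(u)\,\Theta\big(v(u),A_rw(u)\big)\,du.
$$

*Then, for $0<\eta\le1$,*

$$
\Big|\int k(r)I(\eta r)\,dr-I(0)\Big|\le CM^C\eta^{2s}.
$$

**Proof.** All constants below are polynomial in $M$ and uniform in $r$. Primes on $\Theta$ denote derivatives in its last argument. Let $\tilde w=\varphi_\eta*w$, and define $\tilde I$ by using $\tilde w$ in place of $w$. Then $\|\tilde w\|_s\le C$ and $\|w-\tilde w\|_\infty\le C\eta^s$. The operator $A_r$ is a contraction on $C^s$ and commutes with convolution. Hence

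$$
I(r)-\tilde I(r)=\int\zeta\,\Theta'(v,A_r\tilde w)\,\big(A_rw-\varphi_\eta*A_rw\big)+O(\eta^{2s})=O(\eta^{2s}), \tag{11}
$$

by (4) with $f=\zeta\Theta'(v,A_r\tilde w)\in C^s$.

Next, $\tilde I^{(N)}(r)$ is a finite linear combination of integrals

$$
\int\zeta\,\Theta^{(l)}(v,A_r\tilde w)\,w_{q_1}\cdots w_{q_l},\qquad q_1\ge\dots\ge q_l\ge1,\quad \sum q_i=N,
$$

where $w_q=\partial_\theta^q\varphi_\eta*\int_0^1t^qw(\cdot+tr\theta)\,dt$ satisfies $\|w_q\|_\infty\le C\eta^{-(q-s)_+}$. Put $q'=N-q_1$.

If $q'\ge s$, then $\sum_i(q_i-s)_+\le N-2s$, so the integral is $O(\eta^{2s-N})$. If $q'<s$, then $f=\zeta\Theta^{(l)}(v,A_r\tilde w)w_{q_2}\cdots w_{q_l}$ is bounded in $C^{s-q'}$. As $q_1>2s-q'$, inequality (5) gives the same bound.

Thus $|\tilde I^{(N)}|\le C\eta^{2s-N}$. By Taylor's formula and the moment conditions on $k$, the assertion holds for $\tilde I$. By (11), it holds for $I$. $\square$

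Insert the partition of unity $\zeta(x/h-j)$ in (9) and (10), and substitute $x=h(j+u)$ and $x'=x+r\ell_i\theta$. We obtain

$$
H_i-T_{2,i}=\kappa^2h^m\sum_j\int\Big[\int k(r)I_{ij\theta}(2^i\tau r)\,dr-I_{ij\theta}(0)\Big]d\theta.
$$

Here $I_{ij\theta}$ is the function in Lemma 2 with

$$
\Theta=\Theta_i,\qquad v(u)=\big(x,\hat g(x),\partial_\theta\hat g(x),e_j(u)\big),\qquad w=\partial_\theta e_j.
$$

Only the values of $v$ and $w$ on $[-2,2]^m$ matter. After multiplication by a fixed cutoff, their $C^s$-norms are at most $CZ_j$.

If $2^i>2Z_j$, the bracket vanishes, because $\rho_i=0$ on $[-2^{i-1},2^{i-1}]^2$. Otherwise, (7) allows us to apply Lemma 2 with $M=CZ_j^2$ and $\eta=2^i\tau$. Since $\kappa^2\tau^{2s}=\ell^{2s}$, summation gives

$$
\sum_i|H_i-T_{2,i}|\le C\ell^{2s}h^m\sum_jZ_j^C.
$$

By Lemma 1 and Minkowski's inequality,

$$
E\Big[\Big(\sum_i|H_i-T_{2,i}|\Big)^21_\Omega\Big]\le C\ell^{4s}. \tag{12}
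$$

*Variance of the second-order term:* A derivative of $\Phi_i$ in $y$ or $y'$ produces a factor of at most $C/(\kappa\ell_i)$, since $\kappa\ell_i\le\delta$. So (7) gives $|\phi_i|\le C\ell_i^{-m-2}$. On the support of $\phi_i$ we have $x\in D'$ and $|x'-x|\le\ell_i$. Given $x$ and $x'$, the variable $y$ lies in an interval of length $C2^i\delta$. Given also $y$, the variable $y'$ lies in an interval of length $C2^i\kappa\ell_i$. Consequently, by (2),

$$
n^{-2}\iint\phi_i^2\le Cn^{-2}4^i\delta\kappa\ell_i^{-m-3}=C2^{-(m+1)i}\ell^{4s}.
$$

For the remaining terms of (6), note that

$$
\int_S\phi_i(X,X')\,dX'=\int\partial_y\Phi_i\big(X,(x',g(x'))\big)\,dx'.
$$

By (7), this is at most $C2^i\kappa/\ell_i=C\kappa/\ell$ in absolute value. Since $|e(x')-e(x)|\le L\kappa\ell_i$, it vanishes unless $|y-g(x)|\le3L\kappa\ell_i\le3L^2\kappa\ell$. The same statements hold with the two variables exchanged. These terms therefore contribute at most $CL^2\kappa^3/(n\ell)=CL^2\tau^{m+2}\ell^{4s}$ to (6). As $\tau$ is a negative power of $n$, summing standard deviations over $i\le J$ yields

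$$
\operatorname{Var}'\sum_iU^{(2)}(\phi_i)\le C\ell^{4s}. \tag{13}
$$

*Linear term and volume:* Lemma 1 gives $|\omega|\le C(1+Lh^{\beta-2})$, and $\phi$ vanishes on $S$ outside a set of volume $CL\delta$. Hence, by (1) and (2),

$$
\operatorname{Var}'U^{(1)}(\phi)\le C\big(Ln^{-2\gamma_1}+L^3\kappa^4h^m\big)\le C\big(Ln^{-2\gamma_1}+\ell^{4s}\big). \tag{14}
$$

Also $\hat S\subset S$ and $|S\setminus\hat S|\le CL\delta$. It follows that $\hat V\le2V$ and $|\hat V-V|\le C|U^{(1)}(1_{\hat S})-|\hat S|/V|$. Therefore

$$
E'(\hat V-V)^2\le CL\delta/n=CLn^{-2\gamma_1}. \tag{15}
$$

Write $U_1=U^{(1)}(\phi)$ and $U_2=\sum_iU^{(2)}(\phi_i)$. Their conditional means are bounded, since $|E'U_1|\le CL\delta(1+Lh^{\beta-2})$ and $|E'U_2|\le CL^2\kappa^2$. By (8)–(10),

$$
\begin{aligned}
\hat T-T={}&\hat V(U_1-E'U_1)+\hat V^2(U_2-E'U_2)\\
&+(\hat V-V)E'U_1+(\hat V^2-V^2)E'U_2+\sum_i(H_i-T_{2,i}).
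\end{aligned}
$$

The theorem follows from (12)–(15) on summing over the charts. $\square$

We now supply the postponed proof.

**Proof of Lemma 1.** Let $P_j^*$ be the Taylor polynomial of $g$ at $hj$, of degree less than $\beta$, shifted upwards by $C\delta$ so that $g\le P_j^*\le g+2C\delta$ on $Q_j$. Divide $Q_j$ into $M^m$ equal subcubes, where the constant $M$ will be chosen shortly. Let $\xi_j$ be the least $t$ such that above every subcube there is a first-half observation $(x,y)\in B$ with $y\ge g(x)-t\delta$. Since $n\delta h^m=1$,

$$
\Pr(\xi_j>t)\le Ce^{-ct},\qquad 0\le t\le b/(2\delta). \tag{16}
$$

Suppose that $\xi_j<\infty$. The polynomial $P_j^*$ is feasible. Let $P$ be any feasible polynomial with $\int_{Q_j}P\le\int_{Q_j}P_j^*$, and put $p=P-P_j^*$. Then $p\ge-C(1+\xi_j)\delta$ at some point of each subcube.

By equivalence of norms on polynomials, the oscillation of $p$ on a subcube is at most $C_1\|p\|_\infty/M$, and $\|p\|_\infty$ is at most $C_2$ times the mean of $|p|$ on $Q_j$. Here $C_1$ and $C_2$ do not depend on $M$. As $\int p\le0$, the mean of $|p|$ is at most twice that of its negative part. Thus

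$$
\|p\|_\infty\le C(1+\xi_j)\delta+2C_1C_2\|p\|_\infty/M.
$$

Take $M\ge4C_1C_2$. Then the minimizer exists, and $|P_j-P_j^*|\le C(1+\xi_j)\delta$ on $Q_j$.

By Taylor's theorem and equivalence of norms, $\delta^{-1}(g-P_j)(h(j+\cdot))$ has norm at most $C(1+\xi_j)$ in $C^\beta([-1,1]^m)$. Since $e=\sum_i\zeta(\cdot/h-i)(g-P_i)$ near $D'$, we may take $Z_j=C(1+\max_{|i-j|_\infty\le4}\xi_i)$. Let $\Omega$ be the event that all $Z_j$, in all charts, are at most $L$. For $C_0$ large, (16) gives the probability and moment bounds.

Finally, on $Q_j$ write $\hat g=P_j^*+\sum_i\zeta(\cdot/h-i)(P_i-P_j^*)$. On $\Omega$, each polynomial $P_i-P_j^*$ that occurs is $O(L\delta)$ on $Q_i$. The second derivatives of the sum are therefore $O(L\delta h^{-2})$, while those of $P_j^*$ are bounded. $\square$

**Remark 1.** Without the last term in (8), the quadratic remainder has order $\kappa^2=n^{-2(\beta-1)/(\beta+d-1)}$. For $\beta=d=2$ this is the rate $n^{-2/3}$ of the convex hull and the $\alpha$-shape. The second-order term multiplies the exponent by $1+m/(4\beta+m-1)$.

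The graph cut of García Trillos, Slepčev and von Brecht (2017) is also a statistic of pairs, with bias quadratic in the bandwidth for smooth sets. It requires points outside $S$, and their bias and variance bounds give the exponent $\min\{2/5,4/(d+5)\}$. For $\beta=2$, Theorem 1 gives a strictly larger exponent than both this and $2/(d+1)$, in every dimension. It applies to their sampling model by discarding the outside points.

**Remark 2.** Several ingredients are borrowed. Local polynomial frontier estimators go back to Korostelev and Tsybakov (1993) and Hall, Park and Stern (1998). First-order corrections by sample splitting, and the exponent $\gamma_1$, belong to the work on volumes and boundary functionals cited in the introduction. The use of coarser bandwidths for rarer pilot errors, which removes logarithms from the term $n^{-\gamma_2}$, resembles the truncation schemes of Robins, Li, Tchetgen and van der Vaart (2008).

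## 4. Lower bounds for the estimation of $\operatorname{Per}(S)$

We now show that both exponents in Theorem 1 are optimal. As in Bickel and Ritov (1988), we compare mixtures of rapidly oscillating perturbations. Here the oscillations are placed on top of a random affine function, whose height and slope the data cannot resolve.

**Remark 3.** For $\beta<\beta_d$, Theorems 1 and 2 match up to constants. For $\beta\ge\beta_d$ a factor $\sqrt{\log n}$ separates them, and we have not removed it. The estimator uses knowledge of $\beta$ and $R$. The lower bound concerns samples from $S$, and we do not claim it when points outside $S$ are also observed.

**Theorem 2.** *Let $d\ge2$, $\beta>1$ and $R\ge R_0(d,\beta)$. Then, for all large $n$,*

$$
\inf_{\hat P}\sup_{S\in\mathcal S(\beta,R)}\Big(E\big(\hat P-\operatorname{Per}(S)\big)^2\Big)^{1/2}\ge c\big(n^{-\gamma_1}+n^{-\gamma_2}\big),
$$

*where the infimum is over all estimators. If $\beta\ge2$, the bound remains true when the supremum is restricted to convex sets.*

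**Proof.** Let $S_0$ be the unit ball, and let $g_0(x)=\sqrt{1-|x|^2}$ on a cube $D$ centred at the origin and contained in $\{|x|\le1/2\}$. Choose $\asymp h^{-m}$ disjoint cells $x_j+h(-1,1)^m$ in $D$. Put $f(x_j+hu)=\varepsilon\delta G_j(u)$ on the cells and $f=0$ elsewhere. The profiles $G_j\ge0$ will be smooth, supported in $(-1,1)^m$, and uniformly bounded in $C^\beta$. Define

$$
S_f=S_0\cup\{(x,y):x\in D,\ g_0(x)<y\le g_0(x)+f(x)\}.
$$

Then $\|f\|_\beta\le C\varepsilon$. For a small fixed $\varepsilon$ and $R\ge R_0$, the set $S_f$ belongs to $\mathcal S(\beta,R)$, and it is convex if $\beta\ge2$.

It suffices to prove the bound when a Poisson process of intensity $2n/|S_0|$ on $S_f$ is observed. Except with probability $e^{-cn}$, this process has at least $n$ points, and $n$ of them chosen at random form a uniform sample. We may assume that estimators are bounded, so the exceptional event is negligible.

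The points in $S_0$ carry no information, and the cells are independent. In cell $j$, use the coordinates $u$ and $t=(y-g_0(x))/(\varepsilon\delta)$. The points above $g_0$ then form a Poisson process on $\{0<t\le G_j(u)\}$, of constant intensity $\lambda=2\varepsilon/|S_0|$.

Put $A(p)=\sqrt{1+|p|^2}$. We have $\operatorname{Per}(S_f)=\operatorname{Per}(S_0)+\sum_j\Delta_j$, where $\Delta_j$ is the integral of $A(\nabla g_0+\nabla f)-A(\nabla g_0)$ over cell $j$. The function $A$ is convex with bounded Hessian, and $\nabla A(\nabla g_0(x))=-x$. An integration by parts therefore gives

$$
m\varepsilon\delta h^m\int G_j\le\Delta_j\le Ch^m(\delta+\kappa^2). \tag{17}
$$

Fix a smooth $\psi$ with values in $[0,1]$, supported in $(-1,1)^m$ and equal to one on $[-1/2,1/2]^m$.

*The exponent $\gamma_1$:* Let $G_j=\sigma_j\psi$, where the $\sigma_j$ are independent fair bits. By (17), $\Delta_j=\sigma_jc_j$ with $c_j\ge c\delta h^m$. With probability at least $1/2$, cell $j$ has no points above $g_0$. In that case the posterior odds of $\sigma_j=1$ equal the constant $\exp(-\lambda\int\psi)$. The bits remain independent under the posterior. So the Bayes risk for squared error is at least $c\sum_jc_j^2\ge c\delta^2h^m=cn^{-2\gamma_1}$.

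*The exponent $\gamma_2$:* We may now assume that $\gamma_2<\gamma_1$. Let $\alpha_0$ and the coordinates of $\alpha\in\mathbb R^m$ be independent and uniform on $[0,1]$, and set

$$
G^\circ(u)=\psi(u)(m+1+\alpha_0+\alpha\cdot u),\qquad G^*=(2m+3)\psi.
$$

Consider those *blocks* $\tau(z+(-1,1)^m)$, $z\in2\mathbb Z^m$, that are contained in $[-1/2,1/2]^m$. For $q\in\{1,2\}$, let

$$
W_q(u)=\tau^\beta\sum_z\zeta(u/\tau-z)\cos(2\pi q\,e_1\cdot u/\tau+\vartheta_z),
$$

where $e_1$ is the first coordinate vector. The phases $\vartheta_z$ are uniform on $[0,2\pi]$, and are independent of each other and of $(\alpha_0,\alpha)$. Then $\|W_q\|_\beta\le C$ and $0\le G^\circ+W_q\le G^*$.

Under prior $q$, the profiles $G_j$ are independent. Each equals $G^*$ with probability $1/2$, and is otherwise distributed as $G^\circ+W_q$. Let $\Pi_q$ be the resulting law of the points in one cell. The following bound is proved at the end of the section.

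**Lemma 3.** *The squared Hellinger distance between $\Pi_1$ and $\Pi_2$ is at most $C\tau^{4\beta+m-1}=Ch^m$.*

There are $O(h^{-m})$ cells. The Hellinger affinity of the two mixtures is therefore bounded away from zero, and every test between them has error probabilities whose sum is at least some $c>0$.

Next we compare the perimeters. On a cell with profile $G^\circ+W_q$, the boundary has gradient $p+w_q$, where $p=\nabla g_0+\varepsilon\kappa\nabla G^\circ$ and $w_q=\varepsilon\kappa\nabla W_q=O(\ell^s)$. These two vectors are independent, and $Ew_q=0$. On block $z$,

$$
Ew_2w_2^\top-Ew_1w_1^\top=6\pi^2\varepsilon^2\ell^{2s}\zeta(u/\tau-z)^2e_1e_1^\top.
$$

The Hessian of $A$ is uniformly positive on bounded sets, and the blocks fill a fixed fraction of $D$. A second-order expansion of $A$ about $p$ thus shows that the prior means $\mu_1,\mu_2$ of the perimeter satisfy

$$
\mu_2-\mu_1\ge c\ell^{2s}-C\ell^{3s}\ge c\ell^{2s}/2.
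$$

On the other hand, by (17) and independence, the prior standard deviations are at most $Ch^{m/2}(\delta+\kappa^2)$. This is $o(\ell^{2s})$, by (1), (2) and $\gamma_2<\gamma_1$. So, under prior $q$, the perimeter is within $(\mu_2-\mu_1)/4$ of $\mu_q$ with probability tending to one.

Given an estimator $\hat P$, consider the test that compares it with $(\mu_1+\mu_2)/2$. Under one of the two priors this test errs with probability bounded away from zero. Under that prior, $|\hat P-\operatorname{Per}(S_f)|\ge(\mu_2-\mu_1)/4$ also has probability bounded away from zero. Since $\ell^{2s}=n^{-\gamma_2}$, the theorem follows. $\square$

The proof of Lemma 3 rests on the fact that only close pairs of points can distinguish the two priors.

**Proof of Lemma 3.** We use three properties of $W_q$. First, $\int W_q=0$, because the integer translates of $\zeta$ sum to one. Second, the law of $W_q(u)$ at any single point does not depend on $q$. Third, $|W_q|\le\tau^\beta$ and $|\nabla W_q|\le C_1\tau^{s}$ for both values of $q$.

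Let $\Pi^*$ be the Poisson law for the profile $G^*$. At a configuration $\{(u_i,t_i)\}$, the density of $\Pi_q$ with respect to $\Pi^*$ is

$$
p_q=\frac12+\frac12E\Big[e^{\lambda\int(G^*-G^\circ)}\Pr\big(W_q(u_i)\ge b_i\text{ for all }i\mid G^\circ\big)\Big],
\qquad b_i=t_i-G^\circ(u_i).
$$

The exponential is bounded. The conditional probability is a product of one factor for each block and of indicators that do not depend on $q$.

We claim that the factor of a block is the same for $q=1$ and $q=2$, unless the block contains two points $u_i,u_{i'}$, $i\ne i'$, such that

$$
|b_i|\le\tau^\beta,\qquad |b_i-b_{i'}|\le C_1\tau^s|u_i-u_{i'}|. \tag{18}
$$

This is trivial for an empty block. Otherwise, choose the point of the block with the largest $b_i$. If $|b_i|>\tau^\beta$, both factors are zero or both are one. If $|b_i|\le\tau^\beta$ and (18) fails for all other points of the block, then the constraint $W_q(u_i)\ge b_i$ implies all the others, by the Lipschitz bound. The factor is then a one-point probability, which does not depend on $q$. This proves the claim.

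Now fix two distinct points of one block, and put $\theta=(u_i-u_{i'})/|u_i-u_{i'}|$. Since $\psi=1$ on the block,

$$
b_i-b_{i'}=t_i-t_{i'}-|u_i-u_{i'}|\,\alpha\cdot\theta.
$$

The variable $\alpha\cdot\theta$ has density at most $\sqrt m$. So the second condition in (18) has probability at most $C\tau^s$, and it is impossible unless $|t_i-t_{i'}|\le C\tau$. Given $\alpha$, the first condition has probability at most $2\tau^\beta$, because $\alpha_0$ is uniform. A union bound over pairs gives

$$
|p_1-p_2|\le C\tau^{2\beta-1}\mathcal N,
$$

where $\mathcal N$ is the number of pairs of points within distance $C\tau$ of each other in $\mathbb R^{m+1}$.

Under $\Pi^*$, the intensity is bounded and the points lie in a bounded set. The factorial moment formula for Poisson processes then gives $\int\mathcal N^2\,d\Pi^*\le C\tau^{m+1}$. Indeed, coinciding pairs contribute $O(\tau^{m+1})$ and distinct pairs contribute $O(\tau^{2(m+1)})$. Since $p_1,p_2\ge1/2$, we conclude that

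$$
\int(\sqrt{p_1}-\sqrt{p_2})^2\,d\Pi^*\le\frac12\int(p_1-p_2)^2\,d\Pi^*\le C\tau^{4\beta+m-1}.\qquad\square
$$

## References

Aaron, C., Cholaquidis, A. and Fraiman, R. (2022). Estimation of surface area. *Electron. J. Stat.* **16**.

Arias-Castro, E., Pateiro-López, B. and Rodríguez-Casal, A. (2019). Minimax estimation of the volume of a set under the rolling ball condition. *J. Amer. Statist. Assoc.* **114**.

Arias-Castro, E. and Rodríguez-Casal, A. (2017). On estimating the perimeter using the alpha-shape. *Ann. Inst. Henri Poincaré Probab. Stat.* **53**.

Baldin, N. and Reiß, M. (2016). Unbiased estimation of the volume of a convex body. *Stochastic Process. Appl.* **126**.

Bickel, P.J. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā Ser. A* **50**.

Bräker, H. and Hsing, T. (1998). On the area and perimeter of a random convex hull in a bounded convex set. *Probab. Theory Related Fields* **111**.

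Cuevas, A., Fraiman, R. and Rodríguez-Casal, A. (2007). A nonparametric approach to the estimation of lengths and surface areas. *Ann. Statist.* **35**.

García Trillos, N., Slepčev, D. and von Brecht, J. (2017). Estimating perimeter using graph cuts. *Adv. in Appl. Probab.* **49**.

Gayraud, G. (1997). Estimation of functionals of density support. *Math. Methods Statist.* **6**.

Giné, E. and Nickl, R. (2008). A simple adaptive estimator of the integrated square of a density. *Bernoulli* **14**.

Hall, P., Park, B.U. and Stern, S.E. (1998). On polynomial estimators of frontiers and boundaries. *J. Multivariate Anal.* **66**.

Jiménez, R. and Yukich, J.E. (2011). Nonparametric estimation of surface integrals. *Ann. Statist.* **39**.

Kim, J.-C. and Korostelev, A. (2000). Estimation of smooth functionals in image models. *Math. Methods Statist.* **9**.

Korostelev, A.P. and Tsybakov, A.B. (1993). *Minimax Theory of Image Reconstruction*. Springer.

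Pateiro-López, B. and Rodríguez-Casal, A. (2008). Length and surface area estimation under smoothness restrictions. *Adv. in Appl. Probab.* **40**.

Rényi, A. and Sulanke, R. (1964). Über die konvexe Hülle von $n$ zufällig gewählten Punkten II. *Z. Wahrsch. Verw. Gebiete* **3**.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In *Probability and Statistics: Essays in Honor of David A. Freedman*. IMS.

Triebel, H. (1983). *Theory of Function Spaces*. Birkhäuser.

Walther, G. (1999). On a generalization of Blaschke's rolling theorem and the smoothing of surfaces. *Math. Methods Appl. Sci.* **22**.
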